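# Functoriality and finiteness for Webster's knot homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Webster attached a bigraded homology to every link labeled by irreducible representations of a simple Lie algebra. We prove his two conjectures about this invariant, in all types and over any field. When the labels are minuscule, it is functorial for cobordisms in $S^3\times[0,1]$, with no scalar ambiguity. When some label is not minuscule, it is infinite dimensional, whatever the link. Both proofs rest on an analogue of Lee's deformation, built from curved complexes over the tensor product algebras.

## 1. Introduction

### 1.1. Knot homology and cobordisms

Fix a simple complex Lie algebra $\mathfrak g$ and a field $\Bbbk$. The main theorem of [W] constructs a bigraded vector space $\mathcal K(L)$ for each oriented link $L$ with components labeled by dominant weights. Its Euler characteristic is the Reshetikhin–Turaev invariant. For minuscule labels, Webster proposed maps for link cobordisms and conjectured that they are well defined [W, Conj. 8.13]. He also conjectured that no other labels give finite dimensional homology [W, Conj. 8.5].

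Our cobordisms are oriented, with labeled components. A change of framing only shifts $\mathcal K(L)$, and we frame $L$ so that the sublink carrying any given label has total self-linking zero. Degrees are pairs (homological, internal). Put
$$\delta_\lambda=\big(2\rho^\vee(\lambda),\,-2\langle\lambda,\rho\rangle\big).$$

**Theorem A.** *Suppose all labels are minuscule. The isomorphisms, units and counits in Webster's prescription can be chosen so that the map $\mathcal K(\Sigma)\colon\mathcal K(L)\to\mathcal K(L')$ of a cobordism $\Sigma\subset\mathbb R^3\times[0,1]$ depends only on its isotopy class, relative to the boundary, in $S^3\times[0,1]$. These maps respect composition and split union. If $\Sigma$ has components $\Sigma_c$ with labels $\lambda_c$, then $\mathcal K(\Sigma)$ has degree $-\sum_c\chi(\Sigma_c)\delta_{\lambda_c}$.*

**Theorem B.** *For every labeled link $L$, the space $\mathcal K(L)$ is finite dimensional if and only if all labels of $L$ are minuscule.*

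A monoidal functor on link cobordisms sends the unknot to a dualizable vector space, which is finite dimensional. So the hypothesis of Theorem A cannot be weakened.

**Corollary C.** *The homology of $\lambda$-labeled links extends to a monoidal functor on cobordisms if and only if $\lambda$ is minuscule.*

We also prove that the algebra of a minuscule unknot is commutative (Corollary 4.6), which was left open in [W, §8.4].

### 1.2. Earlier work

Khovanov homology is functorial up to sign by [J, Kh], and the signs were removed in [CMW, Bl]. Ehrig, Tubbenhauer and Wedrich [ETW] proved functoriality of Khovanov–Rozansky homology for all minuscule labels in type A. Morrison, Walker and Wedrich [MWW] extended this to $S^3$. These theories agree with $\mathcal K$ by Mackaay–Webster [MW]. We know of no earlier functoriality theorem for $\mathcal K$ in other types. The spin link homology of [BER] is a different construction.

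Infinite dimensionality was found by computation for some unknots in type A; see [W, §8.2], [Ca] and [H]. It is often quoted as a general feature of non-minuscule labels, but we know of no earlier proof in all types, even for the unknot.

Several of our methods have precedents.

- Checking movie moves inside one-dimensional Hom spaces is Khovanov's method [Kh].
- Normalizing maps through Lee's deformation [Lee] follows [Bl, ETW, Sa].
- Our curved complexes are the systems of higher homotopies of Shamash and Eisenbud [E]. Such complexes appear in link homology in [GH, CLS]. Our curvature is suggested by the relation between centers and deformations of Koszul duals [BLPPW].
- The flat families of Section 6 are instances of Webster's unfurling [W2]. We use one of them in the spirit of the link-splitting deformation [BS].

### 1.3. Summary

- Section 2 states the results of [W] that we use.
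- Section 3 shows that the two sides of each movie move lie in a common one-dimensional space.
- Section 4 constructs the deformation and proves that it is semisimple for minuscule labels.
- Section 5 uses it to fix all scalars, proving Theorem A in $\mathbb R^3\times[0,1]$.
- Section 6 deforms the red strands and passes to $S^3\times[0,1]$.
- Section 7 proves Theorem B. After reducing to simply-laced type, we show that the deformation sees only extremal weights. It preserves the Euler characteristic of finite dimensional homology, so finite dimensionality forces every weight to be extremal.

### Notation

We follow the conventions of [W]. Let $\Gamma$ be the Dynkin diagram and $W$ the Weyl group, and put $\mu^i=\alpha_i^\vee(\mu)$ and $\lambda^*=-w_0\lambda$. A weight of $V_\lambda$ is **extremal** if it lies in $W\lambda$. We call $\lambda$ **minuscule** if all weights of $V_\lambda$ are extremal; then all $\mu^i$ lie in $\{0,\pm1\}$.

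Modules are finitely generated right modules unless stated otherwise, and $\operatorname{Ext}^n$ includes all internal degrees. We suppress grading shifts where they play no role. We write complexes of bimodules as functors. Morphisms between them are always taken in the derived category of bimodules.

## 2. The tensor product algebras

For $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_\ell)$, let $T^{\boldsymbol\lambda}=\bigoplus_\mu T^{\boldsymbol\lambda}_\mu$ be the algebra of red and black strand diagrams of [W, §4]. It is graded and finite dimensional. Its modules carry a categorical $\mathfrak g$-action by functors $E_i,F_i$. We use the following facts, numbered as in the arXiv version of [W].

**(W1) Classes** [Thm. 4.38, Prop. 5.31, Cor. 5.32]. Give $V_{\boldsymbol\lambda}=\bigotimes V_{\lambda_j}$, at $q=1$, the product of the Shapovalov forms. An idempotent $e(\mathbf i,\kappa)$ determines $p_{\mathbf i}^\kappa\in V_{\boldsymbol\lambda}$: read it from the left, tensoring with a highest weight vector at each red strand and applying $F_i$ at each black strand. Every module has a class $[M]\in V_{\boldsymbol\lambda}$, characterized by
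$$\dim Me(\mathbf i,\kappa)=\langle p^\kappa_{\mathbf i},[M]\rangle .$$
The class determines the composition factors, and $[e(\mathbf i,\kappa)T^{\boldsymbol\lambda}]=p^\kappa_{\mathbf i}$. Hence $\chi\operatorname{Ext}^*(M,N)=\langle[M],[N]\rangle$ when $M$ has finite projective dimension. Also, $T^{\lambda_1+\dots+\lambda_\ell}=eT^{\boldsymbol\lambda}e$ for an idempotent $e$ with $eT^{\boldsymbol\lambda}$ faithful.

**(W2) Standardization** [§§5.1, 5.2, 5.4]. Dividing $\boldsymbol\lambda$ into consecutive blocks gives an exact functor $\mathbb S$ with $[\mathbb S(\boxtimes M_j)]=\bigotimes[M_j]$. The modules $E_i\mathbb S(\boxtimes M_j)$ and $F_i\mathbb S(\boxtimes M_j)$ are filtered by the results of acting in one factor. In particular, there is an exact sequence
$$0\to\mathbb S(F_iM_1\boxtimes M_2)\to F_i\mathbb S(M_1\boxtimes M_2)\to\mathbb S(M_1\boxtimes F_iM_2)\to0.\tag{2.1}$$

The algebra is standardly stratified by tuples of weights. For tuples with the same sum, $\boldsymbol\mu\le\boldsymbol\nu$ means $\sum_{j\ge k}\mu_j\le\sum_{j\ge k}\nu_j$ for all $k$. If $M_j,N_j$ are $T^{\lambda_j}$-modules of weights $\mu_j,\nu_j$, then
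$$\operatorname{Ext}^*(\mathbb S(\boxtimes M_j),\mathbb S(\boxtimes N_j))=0\quad\text{unless }\boldsymbol\mu\le\boldsymbol\nu.\tag{2.2}$$
For simple $M_j$, the heads of the modules $\mathbb S(\boxtimes M_j)$ are the simples of stratum $\boldsymbol\mu$. Their other composition factors lie in lower strata.

If each $\mu_j$ is extremal, the simples $M_j$ are unique and projective [Prop. 7.2], and we write $\Delta_{\boldsymbol\mu}=\mathbb S(\boxtimes M_j)$. This module has finite projective dimension, and $\operatorname{Ext}^*(\Delta_{\boldsymbol\mu},\Delta_{\boldsymbol\mu})=\Bbbk$. For minuscule labels these are the standard objects of a highest weight category, and $\mathcal K(L)$ is finite dimensional [Prop. 8.3].

**(W3) Crossings** [Lems. 6.9, 6.12, Cor. 6.11, Thm. 6.15]. A positive braid generator acts by a derived equivalence $\mathbb B$, given by a bimodule with standard filtrations on both sides. It acts on graded classes by the $R$-matrix, and so by the flip at $q=1$. It commutes with the standardization in which the two crossing strands form a block.

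**(W4) Cups** [Lems. 7.3, 7.19, Props. 7.5, 7.11, §7.3]. Let $L_\lambda$ be the head of the projective $T^{(\lambda,\lambda^*)}_0$-module $\Delta_{(w_0\lambda,\lambda^*)}$. It is killed by every $E_i$, its class is invariant, and $\mathbb BL_\lambda$ is a shift of $L_{\lambda^*}$.

The cup functor $\mathbb K$ is given by a bimodule which is projective on the left. It sends $\Delta_{\boldsymbol\mu}$ to the standardization $\mathbb S(\cdots\boxtimes L_\lambda\boxtimes\cdots)$ with $L_\lambda$ inserted. Its right adjoint $\mathbb K^R$ sends $\mathbb S(\cdots\boxtimes N\boxtimes\cdots)$ to $\Delta_{\boldsymbol\mu}\otimes\operatorname{RHom}(L_\lambda,N)$. For a cup at the far right, $\mathbb KM=\mathbb S(M\boxtimes L_\lambda)$.

**(W5) Invariance** [Prop. 8.1, Thm. 8.6]. Isotopic framed tangles give isomorphic functors, and a curl acts by a shift. The graded Euler characteristic of $\mathcal K(L)$ is the quantum invariant. At $q=1$ it equals $\pm\prod_c\dim V_{\lambda_c}$, the product being over the components of $L$.

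**(W6) Biadjunction** [Thm. 8.11]. For minuscule labels, the cap functor $\mathbb T$ is biadjoint to $\mathbb K$ up to shift. The adjunction maps $1\to\mathbb{TK}$ and $\mathbb{TK}\to1$ have degree $-\delta_\lambda$. The maps $\mathbb{KT}\to1$ and $1\to\mathbb{KT}$ have degree $\delta_\lambda$.

**(W7) Growth** [Thm. 5.28]. For any two graded modules, the sum of homological and internal degree is bounded above on $\operatorname{Ext}^*(M,N)$. We need this only in simply-laced type and characteristic $0$.

## 3. Morphisms between tangle functors

### 3.1. The center in degree zero

For cyclotomic KLR algebras, the degree zero part of the next lemma is the finite type case of a conjecture in [SVV], known there in simply-laced type and characteristic $0$. See also [HS]. The first step of our proof adapts an induction from [CL].

**Lemma 3.1.** *If $T^{\boldsymbol\lambda}_\mu\neq0$, its center is non-negatively graded, with degree zero part $\Bbbk$.*

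*Proof.* By (W1) this center embeds in the center $Z_\mu$ of $T^\lambda_\mu$, where $\lambda=\sum\lambda_j$. We induct on the height of $\gamma=\lambda-\mu$, the case $\gamma=0$ being clear. If $\mu^i<0$, the derived equivalence of [CR, Thm. 6.4] gives a graded isomorphism $Z_\mu\cong Z_{s_i\mu}$. So assume $\mu$ is dominant.

Let $f(\nu)$ be the graded dimension of $\operatorname{End}(F_i1_\nu)$, and put $q_i=q^{d_i}$. For $n=\nu^i>0$, adjunction and $E_iF_i1_\nu\cong F_iE_i1_\nu\oplus1_\nu^{\oplus[n]}$ give
$$f(\nu)=(1+q_i^2+\dots+q_i^{2n-2})\dim_qZ_\nu+q_i^{2n}f(\nu+\alpha_i).$$
By induction, the only endomorphisms of $F_i1_{\mu+\alpha_i}$ of degree $\le0$ are scalars.

Let $I$ be the set of $i$ for which $\mu+\alpha_i$ is a weight of $V_\lambda$. Let $e_i$ be the idempotent requiring the last strand to have label $i$. We have shown that a central element of degree $\le0$ has the form $\sum_{i\in I}a_ie_i$ with $a_i\in\Bbbk$.

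Join distinct $i,j\in I$ if $\mu+\alpha_i+\alpha_j$ is a weight. For such a pair we may assume $\alpha_i^\vee(\alpha_j)\ge-1$. Then $F_i$ is injective on that weight space, so $E_jF_i=F_iE_j$ is nonzero in weight $\mu+\alpha_i$. Thus $e_iT^\lambda_\mu e_j\ne0$, and $a_i=a_j$. It remains to show that the graph $I$ is connected.

Replace $\Gamma$ by the support of $\gamma$. If this is disconnected, the representation is an outer tensor product. Then $I$ meets every component, and its vertices in different components are joined. So assume $\Gamma$ is connected.

We claim that $\mu+\beta$ is a weight for every short positive root $\beta\le\gamma$. Take a maximal counterexample $\beta$. Dominant weights below $\lambda$ occur in $V_\lambda$, so $\mu+\beta$ is not dominant. Hence $\mu^j=0$ and $\beta^j=-1$ for some $j$. Then $(\gamma-\beta)^j>0$, so the short root $\beta+\alpha_j$ is $\le\gamma$. Since $\mu+\beta+\alpha_j=s_j(\mu+\beta)$, this contradicts maximality.

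Thus the short nodes lie in a single component of $I$. For a long node $i\in I$, let $i=i_0,\dots,i_s$ be the path in $\Gamma$ to the nearest short node. The root $\beta=\sum\alpha_{i_k}$ is short, so $\mu+\beta$ is a weight.

- If $s=1$, then $i$ is joined to $i_s$.
- If $s>1$ and $\mu^{i_1}>0$, subtract $\alpha_{i_1},\dots,\alpha_{i_{s-1}}$ from $\mu+\beta$ in turn. The pairing with the root subtracted is positive at each step, so again $i$ is joined to $i_s$.
- If $s>1$ and $\mu^{i_1}=0$, then $\mu+\alpha_i+\alpha_{i_1}=s_{i_1}(\mu+\alpha_i)$ is a weight, and hence so is $\mu+\alpha_{i_1}$. So $i$ is joined to $i_1\in I$.

Induction on $s$ finishes the proof. ∎

### 3.2. Trivial annular links

From here to the end of Section 5, tangles have minuscule labels. A **diagram** $D$ is a word in crossings, cups and caps, each with some vertical strands. An upward strand labeled $\lambda$ contributes $\lambda$ to the sequence $\boldsymbol\lambda$, and a downward one contributes $\lambda^*$.

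We only consider pieces of link diagrams. At each height, every label therefore occurs equally often upward and downward. We only use the algebras $T^{\boldsymbol\lambda}_0$, which are then nonzero.

Let $X_D$ be the complex of bimodules of $D$. We shift each crossing between equal labels by the inverse of the shift of a curl of the same sign. Curls then act trivially.

**Lemma 3.2.** *The adjunctions of (W6) hold for complexes of bimodules, and isotopic diagrams have isomorphic complexes $X_D$.*

*Proof.* Suppose a complex $X$ defines the same functor as a bimodule $Y$. Evaluating on the free module and using naturality gives $X\cong Y$.

Apply this to the second right adjoint of $\mathbb K$. This gives the first claim. It also shows that a cap is a shift of the dual of the cup bimodule, which is projective on the right. So any sequence of caps followed by cups is a shifted bimodule. After composing with crossings, which are invertible, each elementary isotopy has one side of this form. Now use (W5). ∎

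Let $\bar D$ be the reflection of $D$ in a horizontal line, with orientation reversed. For $D,D'$ with the same endpoints, close $\bar DD'$ to a link in the thickened annulus. Call the pair **trivial** if this link is isotopic to a union of parallel copies of the core and small split unknots. Put
$$d(D,D')=\tfrac12\sum_{\text{endpoints of }D}\delta_\lambda\;-\sum_{\text{components of the link}}\delta_\lambda .$$

**Proposition 3.3.** *For a trivial pair, $\operatorname{Ext}^*(X_D,X_{D'})$ vanishes below the homological degree of $d(D,D')$. Its part of degree $d(D,D')$ is one-dimensional.*

*Proof.* By adjunction we can remove a letter from either end of $D$ and attach its reflection to the same end of $D'$. By (W6), this changes degrees by exactly the change in $d(D,D')$. These operations make $D$ an identity, and they also rotate the word $D'$ cyclically. With Lemma 3.2, they show that the assertion depends only on the annular link.

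We may therefore take $D$ to be an identity diagram, and $D'$ to be $D$ with some small circles added. After the shift by $d(D,D')$, the complex $X_{D'}$ is a product $Y$ of functors $\mathbb K^R\mathbb K$.

By (W4), the unit $\Delta\to\mathbb K^R\mathbb K\Delta$ has cone $\Delta\otimes\operatorname{Ext}^{>0}(L_\lambda,L_\lambda)$ for each standard module $\Delta$. The algebra $A=T_0^{\boldsymbol\lambda}$ has a standard filtration, so the cone of $A\to Y$ has cohomology only in positive degrees. Thus $\operatorname{Ext}^{<0}(A,Y)=0$, and $\operatorname{Ext}^0(A,Y)$ is the center of $A$. Apply Lemma 3.1. ∎

### 3.3. Movies

By Carter–Rieger–Saito [CRS], a cobordism is presented by a sequence of **events**. These are elementary isotopies of diagrams, births, deaths and saddles. Two such movies present isotopic cobordisms in $\mathbb R^3\times[0,1]$ exactly when they are related by 31 types of movie moves. We use the oriented list in [Kh, §2]. Move 31 commutes two events occurring in disjoint subwords.

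Assign to each elementary isotopy an isomorphism from Lemma 3.2. Assign to each birth, death and saddle a nonzero multiple of the adjunction map. We make these choices separately for every orientation, labeling and collection of vertical strands. Each movie then gives a morphism.

**Lemma 3.4.** *For each event, and for each of moves 1–30, the first and last frames form a trivial pair $(D,D')$. The associated morphisms have degree $d(D,D')$.*

*Proof.* In each picture of the list, the surface is a union of discs. The discs can be placed in disjoint ranges of the coordinate normal to the plane of the diagram. So the annular link is a stack of knots, one for each disc. A single disc has at most one self-crossing in each of $D$ and $D'$, and these disappear from its knot by Reidemeister moves. Each knot is therefore a core or a small circle.

If a disc meets $D$ in $a$ arcs, its number of saddles exceeds its number of births and deaths by $a-1$. It thus contributes $(a-1)\delta_\lambda$ to the degree, as required. ∎

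We need one sign convention, since $2\rho^\vee(\lambda)$ may be odd. Shift the complex of a letter homologically by $2\rho^\vee(\lambda)$ if it is a leftward cup or cap labeled $\lambda$, or a crossing of two strands labeled $\lambda$. An elementary isotopy changes the number of such letters by an even amount. A birth, death or saddle labeled $\lambda$ changes it by one. After this shift every event has even homological degree.

We always compose these shifted complexes, and undo the shift only when recording degrees. Horizontal composition of events then involves no Koszul signs, and move 31 holds.

## 4. Curved complexes

### 4.1. Lifts

Let $A$ be a finite dimensional algebra with a central element $z$. Let $\xi$ be a variable of homological degree $2$.

**Definition 4.1.** Represent $M\in D^b(A)$ by a bounded above complex $(P,d)$ of finitely generated projectives. A **lift** of $M$ is a series of $A$-linear maps $d_\xi=d+\xi h_1+\xi^2h_2+\cdots$, of total homological degree $1$, with $d_\xi^2=\xi z$.

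For two lifts, the homogeneous series $\sum\xi^kf_k$ of maps between them form a complex. We denote its cohomology by $\operatorname{Hom}_\xi^*(M,N)$. Lifts form a triangulated category. By homological perturbation, $\operatorname{Hom}^*_\xi(M,N)$ is computed by a complex
$$\big(\operatorname{Ext}^*(M,N)[\xi],\ \partial\big),\qquad\partial\equiv0\pmod\xi.\tag{4.1}$$

The **Lee category** is obtained by inverting $\xi$. We write $\operatorname{Lee}(M,N)$ for its morphism spaces, and sometimes set $\xi=1$ to make them $\mathbb Z/2$-graded. If $\operatorname{Ext}^*(M,N)$ is finite dimensional, then
$$\dim\operatorname{Lee}(M,N)\le\dim\operatorname{Ext}^*(M,N),\qquad\chi\operatorname{Lee}(M,N)=\chi\operatorname{Ext}^*(M,N).\tag{4.2}$$

**Lemma 4.2.**

1. *If $\operatorname{Ext}^{<n}(M,N)=0$, then $\operatorname{Hom}^n_\xi(M,N)\to\operatorname{Ext}^n(M,N)$ is bijective.*
2. *A morphism of lifts that is invertible modulo $\xi$ is invertible.*
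3. *If $\operatorname{Ext}^{<0}(M,M)=0$ and $z$ acts on $M$ by zero in $D^b(A)$, then $M$ has a lift, unique up to isomorphism.*

*Proof.* Part (1) follows from (4.1). For (2), extend a contraction of the cone modulo $\xi$. Its commutator with $d_\xi$ is $1+O(\xi)$, which is invertible.

For (3), take $h_1$ to be a null-homotopy of $z$. The obstruction to choosing $h_k$ for $k\ge2$ is the class of $\sum_{0<j<k}h_jh_{k-j}$ in $\operatorname{Ext}^{2-2k}(M,M)=0$. Uniqueness follows from (1) and (2). ∎

Every module killed by $z$ thus has a unique lift. Short exact sequences of such modules give triangles of lifts.

For two pairs $(A,z)$ and $(A',z')$, we lift complexes of bimodules using the element $1\otimes z'-z\otimes1$. Curvatures add under tensor product, so lifts of bimodules compose and act on lifts of modules. If the underlying functor is fully faithful, so is its lift, since this can be checked modulo $\xi$.

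### 4.2. Symmetric functions in the dots

Let $\mathcal Z$ be the tensor product over $i\in\Gamma$ of copies of the ring of symmetric functions, and let $\mathcal Z^+$ be its augmentation ideal. Evaluate the $i$th factor on the dots of the strands labeled $i$. This maps $\mathcal Z$ to the center of every $T^{\boldsymbol\lambda}_\omega$; call the image $\mathcal Z_\omega$. The bubble slides show that $\mathcal Z_\omega$ contains all dotted bubbles. For degree reasons, $\mathcal Z^+$ kills the simple modules and the $\Delta_{\boldsymbol\mu}$.

**Lemma 4.3.** *Each element of $\mathcal Z$ acts in the same way on the two sides of a crossing, cup or cap. The same holds for $M\mapsto\mathbb S(N_1\boxtimes\cdots\boxtimes M\boxtimes\cdots\boxtimes N_r)$ if $\mathcal Z^+$ kills the $N_j$.*

*Proof.* Symmetric functions commute with crossings of all colors. In a cup or a standardization, the additional black strands end on modules killed by $\mathcal Z^+$, so they contribute nothing. Caps and negative crossings follow by adjunction. ∎

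These functors have no negative self-extensions, so they have unique lifts for any $z\in\mathcal Z^+$.

Now take two minuscule labels and a weight $\omega$ with $\omega^i\le0$. The $\mathfrak{sl}_2$-weights that occur lie between $-2$ and $2$. So the Chuang–Rouquier derived equivalence from weight $\omega$ to weight $s_i\omega$ is
$$\Theta=E_i^{(n)}\ \text{ if }\omega^i=-n<0,\qquad\Theta=\operatorname{Cone}(\epsilon\colon F_iE_i\to1)\ \text{ if }\omega^i=0.$$

**Lemma 4.4.** *The isomorphism of centers induced by $\Theta$ identifies $\mathcal Z_\omega$ with $\mathcal Z_{s_i\omega}$.*

*Proof.* Drop the index $i$. If $E$ kills weight $\nu$ and $\nu^i=n$, the curl relation shows that the dot on $F1_\nu$ satisfies a monic polynomial $g$ of degree $n$, whose coefficients are bubbles. The same holds with $E$ and $F$ exchanged.

Suppose $\omega^i=-n<0$. The alphabets on the two sides of $E^{(n)}$ differ by its dots $y_1,\dots,y_n$. The nilHecke relations give $g(u)=\prod(u-y_k)$, with $g$ computed on either side. Hence each of the two subalgebras contains the other.

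Suppose $\omega^i=0$. Put $\nu=\omega+\alpha_i$, and let $Z$ be the center in weight $\nu$, which we may assume nonzero. The unit and the dotted unit give $EF1_\nu\cong1_\nu\oplus1_\nu$. Write $y_1,y_2$ for the dots on $F$ and $E$ in $FE1_\omega$, and $\eta\colon1\to FE$ for the unit. By adjunction:

- $\operatorname{End}(FE)$ has $Z$-basis $1,y_1,y_2,y_1y_2$;
- $\operatorname{Hom}(1,FE)$ has $Z$-basis $\eta,y_1\eta$.

The map $\eta\epsilon$ is nonzero, since $E\epsilon$ is split surjective and $E\eta$ is split injective. It has the degree of a dot and is killed by $y_1-y_2$. With Lemma 3.1 this forces
$$\eta\epsilon=c(y_1+y_2)+c',\qquad c\in\Bbbk^\times,\ c'\in Z.$$

Let $x\in\mathcal Z_\omega$ act on the output of $\Theta$, and let $x'$ be the corresponding central element on the input. The endomorphism $x-x'$ vanishes in the derived category. For a two-term complex this means that it is null-homotopic, say by $h=(b_0+b_1y_1)\eta$.

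On $FE$, the element $x$ acts as $a+by_1$ with $a,b\in\mathcal Z_\nu$, and $x'$ acts as an element of $Z+Zy_2$. Compare the coefficients of $y_1y_2$ and $y_1$ in $x-x'=h\epsilon$. We get $b_1=0$ and $b_0=b/c\in\mathcal Z_\nu$.

On the other term of the complex, $x-x'=\epsilon b_0\eta$ is a bubble enclosing $b_0$. Sliding $b_0$ out writes it as a $\mathcal Z_\omega$-combination of dotted bubbles. Hence $x'\in\mathcal Z_\omega$. Equality follows by dimension. ∎

### 4.3. Semisimplicity

Choose a homogeneous basis $\{m\}$ of $\mathcal Z^+$. Extend scalars to $\mathbb F=\Bbbk(c_m)$, where the $c_m$ are indeterminates, and put
$$z=\sum_mc_m\,m .$$
The sum is finite in each algebra. Its image is a generic element of $\mathcal Z^+_\omega$, meaning that its coordinates are algebraically independent over $\Bbbk$. Vanishing of $\operatorname{Lee}(\Delta_{\boldsymbol\mu},\Delta_{\boldsymbol\nu})$ is unaffected by field extension, so it does not depend on which generic element is used.

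**Theorem 4.5.** *Let all labels be minuscule. In the Lee category for this $z$:*

1. *Distinct $\Delta_{\boldsymbol\mu}$ are orthogonal, each has endomorphisms $\mathbb F[\xi^{\pm1}]$, and every object is a finite sum of their shifts.*
2. *A crossing sends $\Delta_{\boldsymbol\mu}$ to a shift of $\Delta_{s\boldsymbol\mu}$, where $s$ exchanges the two crossing entries.*
3. *A cup sends $\Delta_{\boldsymbol\mu}$ to a sum containing one shift of $\Delta_{(\dots,\nu,-\nu,\dots)}$ for each $\nu\in W\lambda$. A cap sends $\Delta_{(\dots,\nu,\nu',\dots)}$ to a shift of $\Delta_{\boldsymbol\mu}$ if $\nu'=-\nu$, and to zero otherwise.*

*Proof.* **Generation.** Suppose a lift $M$ reduces modulo $\xi$ into the triangulated subcategory generated by a set of standard modules. We claim that $M$ lies in the subcategory generated by their lifts. Choose $\Delta$ maximal in the set. By (4.1), the source of the derived evaluation map $\operatorname{RHom}_\xi(\Delta,M)\otimes_{\mathbb F[\xi]}\Delta\to M$ is built from finitely many shifts of $\Delta$. By (2.2), its cone reduces into the subcategory generated by the other standards. The claim follows by induction.

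**Two strands.** Let $(a,b)\ne(a',b')$ have the same sum $\omega$. We prove $\operatorname{Lee}(\Delta_{(a,b)},\Delta_{(a',b')})=0$ by induction on the height of $\lambda_2-b$. If $b=\lambda_2$, use (2.2). Otherwise choose $i$ with $b^i=-1$, and write $s=s_i$.

If $\omega^i<0$, the filtrations of (W2) show that $\Theta$ sends each $\Delta_{(a',b')}$ to $\Delta_{(sa',sb')}$. By Lemma 4.4 it carries $z$ to a generic element. So it lifts to a fully faithful functor, and we can apply the inductive hypothesis.

Now let $\omega^i=0$, so that $a^i=1$. Put $N=E_i\Delta_{(a,b)}=\Delta_{(a,sb)}$. Then (2.1) reads
$$0\to\Delta_{(sa,sb)}\to F_iN\to\Delta_{(a,b)}\to0.\tag{4.3}$$
The surjection is the counit up to a scalar, since $\operatorname{Hom}(F_iN,\Delta_{(a,b)})=\operatorname{End}(N)$. Hence $\Theta\Delta_{(a,b)}$ is a shift of $\Delta_{(sa,sb)}$. The same filtrations show that $\Theta\Delta_{(a',b')}$ is built from $\Delta_{(a',b')}$ and $\Delta_{(sa',sb')}$. Generation, Lemma 4.4 and induction give the vanishing, unless $(a',b')=(sa,sb)$.

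In that last case, $\operatorname{Ext}^*(F_iN,\Delta_{(sa,sb)})=\operatorname{Ext}^*(N,N)=\mathbb F$. The sum of the dots labeled $i$ acts on $F_iN$ by the new dot. This is nonzero, because the dotted unit spans a summand of $E_iF_iN\cong N\oplus N$. So $z$ acts nontrivially on $F_iN$, and induces a nonzero map $\zeta\colon\Delta_{(a,b)}\to\Delta_{(sa,sb)}$.

By the long exact sequence, $\operatorname{Ext}^*(\Delta_{(a,b)},\Delta_{(sa,sb)})$ has a basis consisting of $\zeta$ and the class of (4.3). The linear term of $\partial$ in (4.1) is composition with $h_1$. Since $dh_1=z$ on the degree zero term of a resolution, $\partial$ sends the class of (4.3) to $\pm\xi\zeta$. So this Lee space vanishes too, and (1) holds for two strands.

**Crossings.** For two strands, the lift of $\mathbb B$ is fully faithful. By (1) it sends each standard to a shift of a standard. The Euler characteristic in (4.2) identifies which one. For more strands, apply standardization, using (W3), Lemma 4.3 and uniqueness of lifts. This proves (2).

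**Any number of strands.** Suppose $\operatorname{Lee}(\Delta_{\boldsymbol\mu},\Delta_{\boldsymbol\nu})\ne0$. By (2), this remains true after any simultaneous permutation of the entries. Moving the $j$th entry to the end and applying (2.2) gives $\mu_j\le\nu_j$ for every $j$. The sums agree, so $\boldsymbol\mu=\boldsymbol\nu$. This proves (1).

**Cups and caps.** Since $E_iL_\lambda=0$, we have $\operatorname{Ext}^*(F_iN,L_\lambda)=0$. Start from the projective cover of $L_\lambda$ and use (4.3) inductively. This gives
$$\dim\operatorname{Ext}^*(\Delta_{(\nu,-\nu)},L_\lambda)=1\qquad(\nu\in W\lambda).\tag{4.4}$$
By (1) and (4.2), $L_\lambda$ becomes a sum of one shift of each $\Delta_{(\nu,-\nu)}$. Standardizing gives the claim for cups. The adjunctions and their triangle identities lift by Proposition 3.3 and Lemma 4.2(1). This gives the claim for caps. ∎

**Corollary 4.6.** *For minuscule $\lambda$, the algebra $\operatorname{Ext}^*(L_\lambda,L_\lambda)$ is commutative of dimension $\dim V_\lambda$.*

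*Proof.* By (4.4), $L_\lambda$ is an iterated extension of $\dim V_\lambda$ shifted costandard modules. Simple modules are self-dual, so $\operatorname{Ext}^*(L_\lambda,-)$ is one-dimensional on each of these. The algebra therefore has dimension at most $\dim V_\lambda$.

On the other hand, $\operatorname{Lee}(L_\lambda,L_\lambda)$ is a product of $\dim V_\lambda$ copies of $\mathbb F[\xi^{\pm1}]$. So equality holds, and $\partial=0$ in (4.1). Thus $\operatorname{Hom}^*_\xi(L_\lambda,L_\lambda)$ embeds in a commutative algebra and surjects onto $\operatorname{Ext}^*(L_\lambda,L_\lambda)\otimes\mathbb F$. ∎

## 5. Functoriality

A **coloring** of a diagram or surface assigns a weight $\nu\in W\lambda$ to each component labeled $\lambda$. At a given height it determines a tuple, with entry $\nu$ on upward strands and $-\nu$ on downward ones. The **highest coloring** takes $\nu=\lambda$ everywhere. Its tuples have sum zero.

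Fix the isomorphisms of Theorem 4.5 for every letter and every $\Delta_{\boldsymbol\mu}$, and set $\xi=1$. Composing them gives, for each diagram,
$$X_D(\Delta_{\boldsymbol\mu})\cong\bigoplus_c\Delta_{\operatorname{top}(c)}[\varepsilon_c].$$
Here $c$ runs over the colorings of $D$ with bottom tuple $\boldsymbol\mu$, and $\varepsilon_c\in\mathbb Z/2$.

The morphism $f\colon X_D\to X_{D'}$ of an event has a unique lift, by Proposition 3.3 and Lemmas 3.4 and 4.2. This lift has matrix entries $f(c,c')\in\mathbb F$. By orthogonality they vanish unless $c$ and $c'$ agree at the endpoints. For a single event, this agreement means exactly that $c$ and $c'$ extend to a coloring of the surface. Adding letters above or below the event tensors its matrix with an identity matrix. No signs arise, since $f$ is even.

For a movie, let $\psi$ be the entry of the composite lift between the highest colorings of its first and last frames.

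**Lemma 5.1.** *If the surface of a movie has no closed components, then $\psi$ is the product of the values of $\psi$ on its events. Moreover, $\psi\ne0$ for each event.*

*Proof.* Expanding the matrix product gives a sum over colorings of the surface which are highest on the first and last frames. Every component meets one of these frames, so there is only one term.

An elementary isotopy involves no closed components. Its matrix therefore has a $1\times1$ block at the highest boundary coloring, and this block is invertible. Each birth, death and saddle occurs in a triangle identity. That is a movie without closed components whose morphism is a nonzero multiple of the identity. Its lift is the same multiple of the identity by Lemma 4.2(1). So both of its factors have $\psi\ne0$. ∎

*Proof of Theorem A in $\mathbb R^3\times[0,1]$.* Unique factorization shows that $\mathbb F^\times/\Bbbk^\times$ is free abelian. Choose a homomorphism $\tau\colon\mathbb F^\times\to\Bbbk^\times$ which is the identity on $\Bbbk^\times$. Rescale the morphism of each event, over $\Bbbk$, so that $\tau(\psi)=1$.

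Let $f$ and $g$ be the two sides of one of moves 1–30. By Proposition 3.3 and Lemma 3.4, they lie in the same one-dimensional $\Bbbk$-space. Elements of this space lift uniquely, so $\psi$ is a $\Bbbk$-linear function on it. Lemma 5.1 gives $\tau(\psi(f))=\tau(\psi(g))=1$. Thus $f=ag$ for some $a\in\Bbbk^\times$, and $a=\tau(a)=1$. Move 31 was checked in §3.3.

The maps on homology therefore depend only on the isotopy class. The triangle identities are among the moves, so the rescaled maps are still units and counits. Compatibility with composition holds by construction, and the degree follows from (W6). A split union can be drawn by stacking diagrams, and this gives the tensor product over $T^\emptyset=\Bbbk$. ∎

## 6. Deforming the red strands

### 6.1. Two flat families

In this subsection the labels are arbitrary. Let $r\in\{1,2,3\}$ be the ratio of squared root lengths, and call every node short if $r=1$. Since $\Gamma$ is a tree, we can rescale generators so that the KLR polynomials are
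$$Q_{ij}(u,v)=\begin{cases}1&i,j\text{ not adjacent},\\ \pm(u-v)&i,j\text{ adjacent, of equal length},\\ \pm(u-v^r)&i,j\text{ adjacent, }i\text{ long, }j\text{ short}.\end{cases}$$
Everything is then defined over the prime field.

Let $\hat{\mathfrak g}$ be the simply-laced Lie algebra obtained by replacing the short part of $\Gamma$ with $r$ copies of itself. Thus $B_n,C_n,F_4,G_2$ give $D_{n+1},A_{2n-1},E_6,D_4$.

Each family consists of a discrete valuation ring $\mathcal O$ with uniformizer $\pi$ and residue field $\Bbbk$, a Lie algebra $\tilde{\mathfrak g}$ whose nodes $\tilde\imath$ lie over those of $\Gamma$, and points $a(\tilde\imath)\in\pi\mathcal O$.

**(I)** Here $\Bbbk$ is a prime field, $\mathcal O$ is $\mathbb Q[[\pi]]$ or $\mathbb Z_p$, and $\tilde{\mathfrak g}=\hat{\mathfrak g}$. In the third case of $Q_{ij}$, replace $v^r$ by $h(v)=\prod_{s=0}^{r-1}(v-s\pi)$. Place the long nodes at $0$ and the $s$th copy of each short node at $s\pi$.

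**(II)** Here $r\le2$, $\mathcal O=\Bbbk[[\pi]]$ and $\tilde{\mathfrak g}=\mathfrak g\oplus\mathfrak g'$. The $Q_{ij}$ are unchanged, and the nodes of the first summand are at $0$. If $r=2$ and $\operatorname{char}\Bbbk\ne2$, take $\mathfrak g'=\hat{\mathfrak g}$, with long nodes at $\pi^2$ and the two copies of the short nodes at $\pm\pi$. Otherwise take $\mathfrak g'=\mathfrak g$, with long nodes at $\pi^2$ and short nodes at $\pi$.

Summing Chevalley generators over the nodes above $i$ embeds $\mathfrak g$ in $\tilde{\mathfrak g}$. For each red label $\lambda$, choose a dominant weight $\tilde\lambda$ restricting to $\lambda$. In the red-black bigon relation, replace $y^{\lambda^i}$ by
$$f_i(y)=\prod_{\tilde\imath\mapsto i}\big(y-a(\tilde\imath)\big)^{\tilde\lambda^{\tilde\imath}}.$$
In the red triple point relation, replace the correction term by the divided difference of $f_i$. This defines an $\mathcal O$-algebra $T_{\mathcal O}$. The usual diagrams define its braiding bimodules and standardization functors.

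Say that $M$ **deforms to** $\tilde M$ if these are the special and generic fibers of a $T_{\mathcal O}$-module which is free of finite rank over $\mathcal O$.

**Proposition 6.1.** *In either family:*

1. *$T_{\mathcal O}$ and its braiding bimodules are free of finite rank over $\mathcal O$. Their generic fibers are the algebra $T^{\tilde{\boldsymbol\lambda}}$ and the braiding bimodules for $\tilde{\mathfrak g}$.*
2. *If $M_j$ deforms to $\tilde M_j$ for each $j$, then $\mathbb S(\boxtimes M_j)$ deforms to $\mathbb S(\boxtimes\tilde M_j)$.*
3. *For the labels $(\tilde\lambda,\tilde\lambda^*)$, the module $L_\lambda$ deforms to $L_{\tilde\lambda}$.*

*The same statements hold for left modules.*

*Proof.* The relations are homogeneous if $\pi$ is regarded as a variable of degree $2$. So the objects in (1) come by base change from graded modules over $\Bbbk[\pi]$ or $\mathbb Z_{(p)}[\pi]$, which are bounded below and finitely generated in each degree. Their special fibers are finite dimensional. By graded Nakayama they are finitely generated.

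Before violated diagrams are killed, the deformed algebra has the polynomial representation of [W, Lem. 4.12], with $f_i$ in place of $y^{\lambda^i}$. Red-red crossings act by the identity. Invert $\pi$ and complete this representation at all points $(a(\tilde\imath_1),\dots,a(\tilde\imath_n))$.

Choose a local coordinate at each $a(\tilde\imath)$ as follows. At short nodes use $h(y)$ in family (I), and $y^2-\pi^2$ at the pairs of points $\pm\pi$ in family (II). Everywhere else use $y-a(\tilde\imath)$. In these coordinates, each $Q_{ij}$ and $f_i$ is a unit times the corresponding polynomial for $\tilde{\mathfrak g}$.

We thus obtain the completed polynomial representation for $\tilde{\mathfrak g}$, which is faithful. Each deformed crossing acts as a unit times the corresponding $\tilde{\mathfrak g}$-crossing. The one exception is a crossing of two different nodes over the same $i$, where the Demazure operator also contributes a power series times the identity diagram.

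This gives a homomorphism to the completed $\tilde{\mathfrak g}$-algebra. By the Chinese remainder theorem its image is dense. It is given by local formulas and preserves the pattern of red and black strands in each idempotent. So the generic fiber of $T_{\mathcal O}$ surjects onto $T^{\tilde{\boldsymbol\lambda}}$, and likewise for the bimodules.

The inclusion $V_{\boldsymbol\lambda}\subset V_{\tilde{\boldsymbol\lambda}}$ is an isometry and commutes with flips. It sends $p^\kappa_{\mathbf i}$ to the sum of the $p^\kappa_{\tilde{\mathbf i}}$ over all sequences $\tilde{\mathbf i}$ above $\mathbf i$. By (W1) and (W3), the target of each surjection therefore has the dimension of the special fiber. A generic fiber cannot be larger than the special fiber. Hence the surjections are isomorphisms and the modules are free, proving (1).

It follows that if $M$ deforms to $\tilde M$, then $[M]$ is the orthogonal projection of $[\tilde M]$ to $V_{\boldsymbol\lambda}$.

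Standardization is induction along horizontal juxtaposition, followed by killing the idempotents with more black strands to the left of a dividing red strand. It commutes with base change and with the identification just made. By (W2), the two fibers in (2) have equal dimension. This proves (2).

For (3), reduce any $T_{\mathcal O}$-lattice in $L_{\tilde\lambda}$. The class of the reduction is the projection of $[L_{\tilde\lambda}]$. This is $\mathfrak g$-invariant and has coefficient $1$ on the lowest $\otimes$ highest weight vector. So it equals $[L_\lambda]$, and the reduction is $L_\lambda$. ∎

### 6.2. From $\mathbb R^3$ to $S^3$

Return to minuscule labels. A generic isotopy of surfaces in $S^3\times[0,1]$ meets $\{\infty\}\times[0,1]$ finitely often. Each meeting inserts the **sweep-around** loop of [MWW] into the movie. In this loop, an arc passes over the rest of the link and returns under it. Equivalently, $\infty$ travels around a meridian.

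Meridians of a component are conjugate up to inversion. So it suffices to show that one such loop for each component acts as the identity.

Put $L$ in bridge position, with the chosen component on the far right at the middle height. Let $C$ and $C'$ be the objects of the lower half and the reflected upper half. Up to shift, $\mathcal K(L)=\operatorname{Ext}^*(C',C)$. Let $R_+$ and $R_-$ be the braid functors carrying the last strand to the far left, over and under the others respectively.

**Lemma 6.2.** *There are isomorphisms $v\colon R_+C\to R_-C$ and $v'\colon R_+C'\to R_-C'$, of the same even degree, with $v\,R_+(f)=R_-(f)\,v'$ for all $f\in\operatorname{Ext}^*(C',C)$.*

*Proof.* In type $G_2$ all labels are $0$ and there is nothing to prove, so assume $r\le2$. Let $\lambda$ be the last entry of the sequence, and let $\mathbb K$ add a cup $(\lambda,\lambda^*)$ on the far right. Let $P_\pm$ carry the left leg of this cup to the far left, over or under the old strands.

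Capping the last two strands gives $R_\pm\cong\mathbb TP_\pm\mathbb K$, up to the shifts of two opposite curls. In particular $\mathbb K$ is faithful. Let $J$ be whichever of $P_-^{-1}P_+$ and its inverse is a positive braid. It suffices to find isomorphisms $\mathbb KC\cong J\mathbb KC$ and $\mathbb KC'\cong J\mathbb KC'$ commuting with every $f$.

Use family (II), labeling the old strands by weights of $\mathfrak g$ and the new pair by weights of $\mathfrak g'$. The algebra of the old strands is undeformed. Standardizing with a deformation of $L_\lambda$ gives an exact functor $\mathbb K_{\mathcal O}$ deforming $\mathbb K$. Put $N=\mathbb K_{\mathcal O}C$ and $N'=\mathbb K_{\mathcal O}C'$.

In the generic fiber, strands belonging to $\mathfrak g$ pass freely through strands belonging to $\mathfrak g'$. That algebra is therefore Morita equivalent to the tensor product of the algebras for the two summands. Under this equivalence $N$ becomes $C\boxtimes L_{\tilde\lambda}$. Every crossing in $J$ becomes the identity, so generically there is an isomorphism of functors $\phi\colon1\to J$.

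The special fiber of $\operatorname{RHom}(N',N)$ computes the homology of the split union of $L$ with an unknot. By Corollary 4.6, this has dimension $\dim\mathcal K(L)\cdot\dim V_\lambda$. The generic fiber has cohomology $\operatorname{Ext}^*(C',C)\otimes\operatorname{Ext}^*(L_{\tilde\lambda},L_{\tilde\lambda})$, which is at least as large. Hence $\operatorname{Ext}^*(N',N)$ is free over $\mathcal O$.

An isotopy gives $J\mathbb KC\cong\mathbb KC$. By Proposition 3.3, $\mathbb KC$ has no negative self-extensions, and its endomorphisms in homological degree $0$ are scalars. So $\operatorname{Hom}(N,JN)$ is free, and modulo $\pi$ it embeds in the one-dimensional space $\operatorname{Hom}(\mathbb KC,J\mathbb KC)$. Write $\phi_N=\pi^mu$, with $u$ a generator. Then $u$ is invertible modulo $\pi$, and hence invertible. Likewise $\phi_{N'}=\pi^{m'}u'$.

Naturality of $\phi$ and the absence of torsion give
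$$\pi^{m'}\,u^{-1}J(\mathbb K_{\mathcal O}f)\,u'=\pi^m\,\mathbb K_{\mathcal O}f.$$
For $f\ne0$, both $u^{-1}J(\mathbb K_{\mathcal O}f)u'$ and $\mathbb K_{\mathcal O}f$ are nonzero modulo $\pi$, so $m=m'$. Cancel the powers of $\pi$ and reduce modulo $\pi$. ∎

*End of the proof of Theorem A.* Perform the sweep-around in three steps:

1. Pull a finger of the last strand to the left, over the others.
2. Swing the lower edge of the finger around the lower half of the link, and the upper edge around the upper half.
3. Retract the finger under the other strands.

By Proposition 3.3, each isomorphism involved is unique up to a scalar. So the loop acts as a multiple of $f\mapsto R_-^{-1}(v\,R_+(f)\,v'^{-1})$. By Lemma 6.2 it acts on $\mathcal K(L)$ as a scalar $a\in\Bbbk^\times$.

The lift of the loop is a degree zero endomorphism of a complex $(\mathcal K(L)\otimes\mathbb F[\xi],\partial)$, congruent to $a$ modulo $\xi$. Since $\mathcal K(L)$ is bounded, its difference from $a$ is nilpotent. So $a$ is its only eigenvalue after inverting $\xi$.

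Its matrix in the colorings is diagonal, because each component of the surface joins a component of $L$ to itself. Thus $a=\psi$. By Lemma 5.1 and our normalization, $a=\tau(\psi)=1$. ∎

## 7. Non-minuscule labels

### 7.1. Only extremal weights survive

In this subsection $\mathfrak g$ is simply laced, $\operatorname{char}\Bbbk=0$, and the labels are arbitrary. We take $z$ to be the sum of all the dots. We keep the internal grading, giving $\xi$ degree $(2,-2)$. The **total degree** is the sum of the two degrees, so $\xi$ has total degree $0$.

For a weight $\nu$ of $V_\lambda$, let $\mathcal Y_\nu$ be the finite set of $T^{(\lambda,\lambda^*)}_0$-modules $Y=\mathbb S(M_1\boxtimes M_2)$, where $M_1,M_2$ are graded self-dual simples of weights $\nu,-\nu$. These modules are killed by $z$.

**Lemma 7.1.** *If $Y\in\mathcal Y_\nu$ and $Y'\in\mathcal Y_{\nu'}$ with $\nu\ne\nu'$, then $\operatorname{Lee}(Y,Y')=0$.*

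*Proof.* Let $n$ and $n'$ be the numbers of black strands in $M_2$ and $M_2'$. If $n=n'$, the strata are incomparable and (2.2) applies.

Otherwise use family (II) with labels $(\lambda,0)$ and $(0,\lambda^*)$. Deform $M_1$ trivially, and deform $M_2$ by adding $\pi$ to every dot. This is allowed because the $Q_{ij}$ are translation invariant. Proposition 6.1 gives flat deformations of $Y$ and $Y'$, on which $z$ acts by $n\pi$ and $n'\pi$.

Choose a projective resolution $P$ of the first deformation. As in Lemma 4.2, choose $d_\xi$ on $P$ with $d_\xi^2=\xi(z-n\pi)$. On $\operatorname{Hom}(P,Y'_{\mathcal O})[\xi]$ this induces an operator $\partial$ with
$$\partial^2=\pm(n'-n)\pi\xi .$$
Choose an $\mathcal O$-basis and write $\partial=\partial_0+\pi\partial_1+\cdots$. Then $\partial_0$ computes $\operatorname{Hom}^*_\xi(Y,Y')$, and
$$\partial_0\partial_1+\partial_1\partial_0=\pm(n'-n)\xi.$$
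So $\xi$ acts by zero on $\operatorname{Hom}^*_\xi(Y,Y')$. ∎

Let $\mathcal C_\nu$ be the triangulated subcategory of the Lee category generated by the shifts of $\mathcal Y_\nu$. These subcategories are mutually orthogonal. By (W2), their direct sum contains every module killed by $z$.

**Proposition 7.2.** *In the Lee category, $L_\lambda$ is isomorphic to a finite sum $P_\lambda$ of shifts of the modules $\Delta_{(\nu,-\nu)}$ with $\nu\in W\lambda$. The class $[P_\lambda]$ is the projection of $[L_\lambda]$ to the extremal weight spaces.*

*Proof.* Take $Y=\mathbb S(M_1\boxtimes M_2)\in\mathcal Y_\nu$, and put $Y^\sigma=\mathbb S(M_2\boxtimes M_1)$. We first show that in the Lee category
$$\mathbb BY\cong Y^\sigma(-\langle\nu,\nu\rangle),\tag{7.1}$$
where the parentheses denote an internal shift.

The complex $\mathbb BY$ is a module. Indeed, the braiding bimodule has a left standard filtration, and standard modules have no higher Tor against proper standard modules such as $Y$.

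The $R$-matrix sends $m\otimes m'$ to $q^{\langle\operatorname{wt}m,\operatorname{wt}m'\rangle}m'\otimes m$, plus terms whose first factor has higher weight. So $\mathbb BY$ has exactly one composition factor in stratum $(-\nu,\nu)$, namely the head of the right side of (7.1). Its other factors lie in lower strata. Adjunction gives a map $Y^\sigma(-\langle\nu,\nu\rangle)\to\mathbb BY$ whose kernel and cokernel lie in lower strata. By Lemma 7.1, the right side of (7.1) is the component of $\mathbb BY$ in its stratum.

For $Y'\in\mathcal Y_{\nu'}$ with $\nu'\neq\nu$, the objects $\mathbb BY'$ and $\mathbb BY$ are orthogonal, since $\mathbb B$ is fully faithful. A shift of $Y'^\sigma$ is a summand of $\mathbb BY'$. So all other components of $\mathbb BY$ vanish, which proves (7.1).

Let $m(\nu)$ be the largest total degree occurring in $\operatorname{Lee}(Y,L_\lambda)$ for $Y\in\mathcal Y_\nu$. By (W7) and (4.1), it is finite whenever the $\mathcal C_\nu$-component of $L_\lambda$ is nonzero.

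Apply $\mathbb B^2$ to both arguments. By (7.1) it shifts $Y$ internally by $-2\langle\nu,\nu\rangle$. By (W4) it shifts $L_\lambda$ by an amount independent of $\nu$. Full faithfulness gives
$$m(\nu)=m(\nu)+2\langle\nu,\nu\rangle+c,$$
with $c$ independent of $\nu$. So all $\nu$ giving nonzero components have the same length.

The component at $w_0\lambda$ is nonzero, because $\operatorname{Ext}^*(\Delta_{(w_0\lambda,\lambda^*)},L_\lambda)$ is one-dimensional. A weight of $V_\lambda$ with the length of $\lambda$ is extremal. Hence only extremal $\nu$ occur.

For such $\nu$, the category $\mathcal C_\nu$ consists of sums of shifts of $\Delta_{(\nu,-\nu)}$. By (4.2), the signed multiplicity of this module in $L_\lambda$ is $\langle[\Delta_{(\nu,-\nu)}],[L_\lambda]\rangle$. The class $[\Delta_{(\nu,-\nu)}]$ is a unit vector spanning the product of the two weight spaces, and the last claim follows. ∎

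### 7.2. Proof of Theorem B

One direction is [W, Prop. 8.3]. For the other, let $\mathfrak g$ and $\Bbbk$ be arbitrary, and suppose $\mathcal K(L)$ is finite dimensional. We may take $\Bbbk$ to be a prime field.

Present $L$ as the plat closure of a braid $\beta$. Inserting full twists changes only the framing, so we may assume $\beta$ is positive. The cups give a module $C=\mathbb S(\boxtimes_jL_{\lambda_j})$. The caps give tensor product with the analogous left module; let $U$ be its linear dual. Up to shift and linear duality,
$$\mathcal K(L)=\operatorname{Ext}^*(\mathbb B_\beta C,U).\tag{7.2}$$

Here caps act by tensor product, as in [W, §§7.1, 8.2]. If they act by $\operatorname{RHom}$, as in [W, §7.3], we again get a space of the form (7.2), after exchanging the two ends of the plat. In that case $U$ is itself a standardization of modules $L_\lambda$. The following argument applies to both conventions.

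By (W5), the Euler characteristic $\chi$ of (7.2) satisfies
$$|\chi|=\prod_c\dim V_{\lambda_c}.$$

Choose a weight $\tilde\lambda_c$ for each component and use family (I). By Proposition 6.1, (7.2) is the cohomology of the special fiber of a bounded below complex of finite free $\mathcal O$-modules. The minimal model of this complex has finite total rank. So its generic fiber has finite dimensional cohomology, with the same $\chi$. This cohomology is (7.2) for $\hat{\mathfrak g}$ in characteristic $0$, with modules $\tilde C$ and $\tilde U$. Applying (W5) again,
$$|\chi|=\big|\langle\beta[\tilde C],[\tilde U]\rangle\big|=\prod_c\dim V_{\tilde\lambda_c}.$$

We now compute $\chi$ in the Lee category for $\hat{\mathfrak g}$. Apply Proposition 7.2 in one factor at a time, using Lemma 4.3. This identifies $\tilde C$ with $P=\mathbb S(\boxtimes_jP_{\tilde\lambda_j})$, which has finite projective dimension. Using (4.2) twice,
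$$\chi=\chi\operatorname{Lee}(\mathbb B_\beta\tilde C,\tilde U)=\chi\operatorname{Lee}(\mathbb B_\beta P,\tilde U)=\langle\beta[P],[\tilde U]\rangle .$$

At $q=1$ the braid permutes the tensor factors. So $\langle\beta[\tilde C],[\tilde U]\rangle$ is, up to sign, the product over components of the trace of the identity on $V_{\tilde\lambda_c}$. Replacing $[\tilde C]$ by $[P]$ inserts the projection to the extremal weight spaces at every cup. Each component contains a cup, so its trace becomes the number of extremal weights. Writing $\hat W$ for the Weyl group of $\hat{\mathfrak g}$, we obtain
$$\prod_c\dim V_{\lambda_c}=\prod_c\dim V_{\tilde\lambda_c}=\prod_c|\hat W\tilde\lambda_c| .$$

Both $\dim V_{\lambda_c}$ and $|\hat W\tilde\lambda_c|$ are at most $\dim V_{\tilde\lambda_c}$. So each $\tilde\lambda_c$ is minuscule, and $V_{\tilde\lambda_c}$ restricts irreducibly to $\mathfrak g$.

If $\mathfrak g$ is simply laced, we are done. Otherwise, consider the nontrivial minuscule representations of $\hat{\mathfrak g}$.

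- For $B_n\subset D_{n+1}$, only the half-spin representations restrict irreducibly. They give the spin representation.
- For $C_n\subset A_{2n-1}$, only the defining representation and its dual do. They give the defining representation.
- For $F_4\subset E_6$ and $G_2\subset D_4$, none do, since $27=26+1$ and $8=7+1$.

In every case $\lambda_c$ is minuscule. ∎

## References

[BS] J. Batson and C. Seed, *A link-splitting spectral sequence in Khovanov homology*, Duke Math. J. 164 (2015).

[Bl] C. Blanchet, *An oriented model for Khovanov homology*, J. Knot Theory Ramifications 19 (2010).

[BER] E. Bodish, B. Elias and D. E. V. Rose, *Spin link homology*, arXiv:2407.00189.

[BLPPW] T. Braden, A. Licata, C. Phan, N. Proudfoot and B. Webster, *Localization algebras and deformations of Koszul algebras*, Selecta Math. 17 (2011).

[CRS] J. S. Carter, J. H. Rieger and M. Saito, *A combinatorial description of knotted surfaces and their isotopies*, Adv. Math. 127 (1997).

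[Ca] S. Cautis, *Clasp technology to knot homology via the affine Grassmannian*, arXiv:1207.2074.

[CL] S. Cautis and A. Lauda, *Implicit structure in 2-representations of quantum groups*, Selecta Math. 21 (2015).

[CLS] S. Cautis, A. Lauda and J. Sussan, *Curved Rickard complexes and link homologies*, arXiv:1901.08195.

[CR] J. Chuang and R. Rouquier, *Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification*, Ann. of Math. 167 (2008).

[CMW] D. Clark, S. Morrison and K. Walker, *Fixing the functoriality of Khovanov homology*, Geom. Topol. 13 (2009).

[ETW] M. Ehrig, D. Tubbenhauer and P. Wedrich, *Functoriality of colored link homologies*, Proc. Lond. Math. Soc. 117 (2018).

[E] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

[GH] E. Gorsky and M. Hogancamp, *Hilbert schemes and $y$-ification of Khovanov–Rozansky homology*, Geom. Topol. 26 (2022).

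[H] M. Hogancamp, *A polynomial action on colored $\mathfrak{sl}_2$ link homology*, arXiv:1405.2574.

[HS] J. Hu and L. Shi, *Piecewise dominant sequences and the cocenter of the cyclotomic quiver Hecke algebras*, arXiv:2206.05953.

[J] M. Jacobsson, *An invariant of link cobordisms from Khovanov homology*, Algebr. Geom. Topol. 4 (2004).

[Kh] M. Khovanov, *An invariant of tangle cobordisms*, Trans. Amer. Math. Soc. 358 (2006); arXiv:math/0207264.

[Lee] E. S. Lee, *An endomorphism of the Khovanov invariant*, Adv. Math. 197 (2005).

[MW] M. Mackaay and B. Webster, *Categorified skew Howe duality and comparison of knot homologies*, Adv. Math. 330 (2018).

[MWW] S. Morrison, K. Walker and P. Wedrich, *Invariants of 4-manifolds from Khovanov–Rozansky link homology*, Geom. Topol. 26 (2022); arXiv:1907.12194.

[Sa] T. Sano, *Fixing the functoriality of Khovanov homology: a simple approach*, J. Knot Theory Ramifications 30 (2021).

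[SVV] P. Shan, M. Varagnolo and E. Vasserot, *On the center of quiver Hecke algebras*, Duke Math. J. 166 (2017).

[W] B. Webster, *Knot invariants and higher representation theory*, Mem. Amer. Math. Soc. 250 (2017), no. 1191; arXiv:1309.3796.

[W2] B. Webster, *Unfurling Khovanov–Lauda–Rouquier algebras*, arXiv:1603.06311.
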